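\documentclass[11pt,oneside,letterpaper]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{Mainthm}{Main Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\renewcommand{\O}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
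\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title{ACC for log canonical thresholds via the trace of Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the ascending chain condition for log canonical thresholds in large characteristic, for pairs of any dimension which admit a log resolution: with dimension and DCC coefficient sets fixed, there is no strictly increasing sequence of thresholds in characteristics tending to infinity. The trace of Frobenius takes the place of both vanishing theorems and the minimal model program. By reduction modulo $p$, we also obtain a new proof of the theorem of Hacon, McKernan and Xu in characteristic zero.
\end{abstract}

\maketitle

\section{Introduction}

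In this paper we use the trace of Frobenius, the map which governs test ideals, to prove a large characteristic form of Shokurov's ACC conjecture for log canonical thresholds. Recall that if $(X,\Delta)$ is a log canonical pair and $M\neq 0$ is an effective $\bR$-Cartier divisor, then
\[
\lct(X,\Delta;M)=\sup\{\,t\geq 0 \mid (X,\Delta+tM)\text{ is log canonical}\,\}.
\]

\begin{Mainthm}[Theorem \ref{thm.Main}]
Fix an integer $n\geq1$, sets $I\subseteq[0,1]$ and $J\subseteq(0,\infty)$ satisfying the descending chain condition (DCC), and a real number $c>0$. There exist $\varepsilon>0$ and $p_0$ with the following property.

Let $(X,\Delta)$ be a log canonical pair of dimension $n$ over an algebraically closed field of characteristic $p\geq p_0$, and let $M\neq0$ be an $\bR$-Cartier divisor. Suppose that the coefficients of $\Delta$ lie in $I$, those of $M$ lie in $J$, and $(X,\Delta+M)$ has a log resolution. Then
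\[
\lct(X,\Delta;M)\notin(c-\varepsilon,c).
\]
In particular, for fixed $n,I,J$, there is no strictly increasing sequence of such thresholds in characteristics $p_i\to\infty$.
\end{Mainthm}

No bound is placed on the embedding dimension, multiplicity or Cartier index of $X$. We do not assume that $X$ is $F$-pure or that it lifts to characteristic zero.

The conjecture is due to V.~Shokurov \cite{Sho}. In characteristic zero it was proved for smooth varieties and local complete intersections by T.~de Fernex, L.~Ein and M.~Musta\c{t}\u{a} \cite{dFEM}, and in general by C.~Hacon, J.~McKernan and C.~Xu \cite{HMX}. The pairs in question do not form a bounded family, so the Main Theorem cannot be deduced from \cite{HMX} by spreading out. Moreover, the proof in \cite{HMX} rests on the minimal model program, Nadel vanishing and Kawamata subadjunction, none of which is available in characteristic $p$ in arbitrary dimension.

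In positive characteristic, C.~Birkar proved the conjecture for surfaces, and for threefolds when $p>5$ \cite{Bir}. K.~Sato proved an analog for $F$-pure thresholds in fixed embedding dimension \cite{Sat}. We know of no earlier result for log canonical thresholds on arbitrary singular varieties of dimension at least four.

The Main Theorem has the following consequence for test ideals.

\begin{cor*}[Corollary \ref{cor.Test}]
In the setting of the Main Theorem, if $\tau(X;\Delta+tM)=\O_X$ for some $t>c-\varepsilon$, then $(X,\Delta+cM)$ is log canonical.
\end{cor*}

\noindent We also deduce the global ACC in large characteristic for varieties whose class group has rank one (Corollary \ref{cor.Global}), and we recover the ACC in characteristic zero (Corollary \ref{cor.CharZero}).

M.~Blickle, K.~Schwede and K.~Tucker \cite{BST} described both multiplier ideals and test ideals as images of trace maps. They showed that sections in the image of trace can be extended from a divisor even though Nadel vanishing fails. We also work with sections on a divisor, but we never determine which of them extend. We use only that those which extend form an algebra closed under the trace of Frobenius. This algebra is not known to be finitely generated, and the argument does not need it to be.

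The proof has four steps.
\begin{enumerate}
\item A threshold just below $c$ gives such an algebra on an exceptional divisor. For this algebra $K+\Gamma$ is big, but is very small compared with the boundary $\Gamma$ (Section \ref{sec.Reduction}).
\item An algebra closed under a multiple of the trace is cut out by valuations whose log discrepancies are bounded above (Section \ref{sec.Valuations}). These stand in for the prime divisors of a canonical model.
\item Base loci of sections with high multiplicity at the generic point give a birationally bounded subvariety, to which a multiple of the trace restricts (Section \ref{sec.Bounded}).
\item On a bounded model of this subvariety, the DCC allows us to stretch a log canonical form far enough to contradict the smallness of $K+\Gamma$ (Section \ref{sec.Proof}).
\end{enumerate}

Several ingredients are adapted from earlier work. Passing to a pair of log general type and then to a log bounded model is the strategy of \cite{HMX}. The function $\theta$ of Section \ref{sec.Proof} and Lemma \ref{lem.Boundary} are modeled on the adjunction and boundedness arguments there. Step (b) adapts V.~Berkovich's proof that the spectrum of a Banach ring is non-empty \cite[Theorem 1.2.1]{Ber}. Step (c) combines the gap argument of \cite{EKL} with Frobenius jets \cite{MS}, $F$-adjunction \cite{Fed,Sch}, and D.~Keeler's method for producing sections \cite{Kee}.

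Finally, we note two limitations. First, $p_0$ depends on $I$, $J$ and $c$ as well as on $n$, so we do not prove the ACC in any one fixed characteristic. Second, we assume that the given pair has a log resolution. This is used only in Section \ref{sec.Reduction}. Resolution is known in dimension three \cite{CP}, and a proof in large characteristic is sketched in \cite{PS}. We rely on neither.

\section{The trace of Frobenius, log discrepancies and stable algebras}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and $q=p^e$. Valuations are real valued and trivial on $k$. A \emph{log resolution} is a projective birational morphism from a smooth variety whose exceptional locus, together with the strict transform of the boundary, is a simple normal crossings divisor.

\subsection{Log discrepancies of forms}
Let $L/k$ be a finitely generated field extension of transcendence degree $d$, and set $\omega_L=\Omega^d_{L/k}$. The trace of Frobenius is the Cartier operator $\Phi\colon\omega_L\to\omega_L$. Explicitly, if $y_1,\dots,y_d$ is a $p$-basis of $L$ and $h=\sum_{0\leq\nu_a<q}h_\nu^q\,y^\nu$, then
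\[
\Phi^e(h\,dy)=h_{(q-1,\dots,q-1)}\,dy,\qquad dy=dy_1\wedge\dots\wedge dy_d.
\]
A \emph{logarithmic form} is a non-zero form $\lambda=\dlog g_1\wedge\dots\wedge\dlog g_d$. It satisfies $\Phi(\lambda)=\lambda$. For a valuation $v$ of $L$ and $s\in\omega_L$, put
\[
A_v(s)=\sup_{\lambda\text{ logarithmic}}v(s/\lambda)\in\bR\cup\{\infty\}.
\]
This is a variant of the constructions in \cite{Tem,Can}. Note that $A_v(us)=v(u)+A_v(s)$ for $u\in L$. If $v$ is $\bZ$-valued, then $A_v(s)\in\bZ\cup\{\infty\}$.

\begin{lemma}\label{lem.A}
\leavevmode
\begin{enumerate}
\item Suppose that $v$ dominates a regular local ring $O$, essentially of finite type over $k$, with fraction field $L$ and regular parameters $z_1,\dots,z_r$. If $\omega$ generates $\Omega^d_{O/k}$, then $A_v(\omega)\geq\sum v(z_a)$. If $r=1$ and $v=\ord_O$, then $A_v(s)=\ord_O(s)+1$ for all $s$.
\item For every $v$ and $s$ we have $A_v(\Phi(s))\geq A_v(s)/p$.
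\end{enumerate}
\end{lemma}

\begin{proof}
The module $\Omega_{O/k}$ has a basis consisting of the $dz_a$ and differentials of units. Also, a logarithmic form has at most a simple pole along a prime divisor. This gives (a).

For (b) we may assume $A_v$ is finite on non-zero forms. Given $\epsilon>0$, choose a logarithmic form $\lambda=\bigwedge\dlog g_a$ with $0\leq A_v(\lambda)\leq\epsilon$. Let $\delta_a$ be the derivations dual to the $\dlog g_a$. For $h\in L^\times$, the form $(\delta_a h/h)\lambda$ is logarithmic or zero, so $v(\delta_ah)\geq v(h)-\epsilon$. Write $s=h\lambda$ and $\Phi(s)=h_0\lambda$. Expanding $h$ in the $p$-basis $g_1,\dots,g_d$ shows that $h_0^p=\prod_a(1-\delta_a^{p-1})h$. Hence $p\,v(h_0)\geq v(h)-d(p-1)\epsilon$. Now let $\epsilon\to0$.
\end{proof}

\subsection{Stable algebras}
Let $\bM$ be the free abelian group on symbols $K,D_1,\dots,D_\ell$. Consider the ring
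\[
\cF_L=\Big(\bigoplus_{j\in\bZ}\omega_L^{\otimes j}\Big)[x_1^{\pm1},\dots,x_\ell^{\pm1}].
\]
It is $\bM$-graded, with $\omega_L$ in weight $K$ and $x_a$ in weight $D_a$. The trace extends uniquely to an additive map $\Phi\colon\cF_L\to\cF_L$ which satisfies $\Phi(y^pz)=y\Phi(z)$ and kills all weights outside $K+p\bM$. It sends weight $K+p\mu$ to weight $K+\mu$.

Let $\cF_L^\times$ be the group of non-zero homogeneous elements. A \emph{real element} is an element of $\cF_L^\times\otimes\bR$, written multiplicatively. Its weight lies in $\bM_\bR$. For instance, if $\Gamma=\sum\gamma_aD_a$, then $x^\Gamma=\prod x_a^{\gamma_a}$ has weight $\Gamma$. Real elements of weight $0$ and $K$ are called \emph{real functions} and \emph{real forms}. The definition of $A_v$ applies unchanged to real forms.

\begin{definition}
A graded $k$-subalgebra $S\subseteq\cF_L$ is \emph{full} if it contains every $x_a$ and every element of $\cF_L^\times$ is a quotient of homogeneous elements of $S$. It is \emph{stable} if in addition $\Phi(S)\subseteq S$.

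Given a full algebra $S$, a real element is \emph{effective} if it is a product of non-negative powers of elements of $S\cap\cF_L^\times$. For $\mu,\mu'\in\bM_\bR$, we write $\mu\preceq\mu'$ if $\mu'-\mu$ is the weight of an effective element. A weight is \emph{big} if it lies in the interior of the cone $\{\mu\succeq0\}$.
\end{definition}

The weights occurring in a full algebra form a semigroup which generates $\bM$. So if $\mu\in\bM$ is big and $\mu'\in\bM$, then $S_{j\mu-\mu'}\neq0$ for all $j\gg0$. Clearing denominators, we see that
\begin{equation}\label{eq.Big}
\text{each finite subset of $L$ lies in $z^{-1}S_{j\mu}$ for all $j\gg0$ and some $0\neq z\in S_{j\mu}$.}
\end{equation}

The Main Theorem will follow from the next result, whose proof occupies Sections \ref{sec.Valuations}--\ref{sec.Proof}. The number $\ell$ is not fixed.

\begin{theorem}\label{thm.Gap}
Fix $d\geq1$ and a DCC set $I\subseteq(0,1]$. There exist $\eta\in(0,\frac12)$ and $p_0$ such that, if $p\geq p_0$ and $\trdeg_kL=d$, then no stable algebra $S\subseteq\cF_L$ and weight $\Gamma=\sum\gamma_aD_a$ with $\gamma_a\in I$ satisfy all of the following.
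\begin{enumerate}
\item $\trdeg_kS_0<d$.
\item There is $\Gamma'=\sum\gamma_a'D_a$, with rational $\gamma_a'\leq\gamma_a$, such that $K+\Gamma'$ is big and
\[
A_v(z^{1/j}x^{-\Gamma'})\geq0
\]
for all $j>0$, all $0\neq z\in S_{j(K+\Gamma')}$, and all valuations $v$ of $L$ trivial on $S_0$.
\item $K+(1-\eta)\Gamma\preceq0$.
\end{enumerate}
\end{theorem}

\section{Thresholds via stable algebras}\label{sec.Reduction}

In this section we attach a stable algebra to a log canonical threshold.

\begin{theorem}\label{thm.Main}
The Main Theorem holds.
\end{theorem}

\begin{proof}[Proof, assuming Theorem \ref{thm.Gap}]
The set $I^+=\{a+cb\mid a\in I\cup\{0\},\ b\in J\cup\{0\}\}\cup\{1\}$ satisfies the DCC. If $n\geq2$, let $\eta$ and $p_0$ be given by Theorem \ref{thm.Gap} for $d=n-1$ and $I^+\cap(0,1]$. Decreasing $\eta$ only strengthens condition (c), so we may assume that $I^+$ does not meet $(1,\frac1{1-\eta}]$. For $n=1$ we impose only this last condition. Put $\varepsilon=\eta c$.

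Suppose that $t=\lct(X,\Delta;M)$ lies in $(c-\varepsilon,c)$, and write $B_u=\Delta+uM$. Since $B_t\geq(1-\eta)B_c$, all coefficients of $B_c$ are at most $1$. Thus no divisor on $X$ computes the threshold.

Let $\pi\colon Y\to X$ be a log resolution. Some exceptional divisor then has log discrepancy zero for $(X,B_t)$ and appears in $\pi^*M$. In particular $n\geq2$. Replace $X$ by an affine open set which meets the center of this divisor and on which $K_X+B_t\sim_\bR0$ and $M\sim_\bR0$.

Let $E_1,\dots,E_r$ be all the exceptional divisors with these two properties, and put $e_j=\ord_{E_j}M>0$. Let $Y'\subseteq Y$ be the complement of the \emph{other} exceptional divisors. Writing $\widetilde B_u$ for the strict transform, we have on $Y'$
\begin{equation}\label{eq.OnYprime}
K_{Y'}+\textstyle\sum E_j+\widetilde B_u\ \sim_\bR\ -(u-t)\sum e_jE_j .
\end{equation}
Fix $u\in(t,c)$ so close to $t$ that the other exceptional divisors have non-negative log discrepancy for $(X,B_u)$.

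\smallskip
\emph{The choice of a divisor.} Let $H$ be ample on $Y$. As $X$ is affine, there is $G\sim-H$ with $\pi_*G\geq0$. For small $\delta>0$, consider on $Y'$ the divisor
\[
\Theta=-(u-t)\textstyle\sum e_jE_j+\delta G+b\,\pi^*M,
\]
where $b$ is the least number making all coefficients along the $E_j$ non-negative. Then $b>0$, so $\Theta\geq0$. By minimality some $E=E_j$ is not a component of $\Theta$. Moreover
\begin{equation}\label{eq.Kodaira}
K_{Y'}+\textstyle\sum E_j+\widetilde B_u\sim_\bR\delta H+\Theta .
\end{equation}

\smallskip
\emph{The algebra.} Let $L=k(E)$, and let $D_1,\dots,D_\ell$ be the components of $\sum E_j+\widetilde B_c$ other than $E$. Set $\Gamma_u=\sum E_j-E+\widetilde B_u$, define $\Gamma_t$ and $\Gamma_c$ likewise, and put $\Gamma=\Gamma_c$. For $\mu=jK+\sum\mu_aD_a$, write $\mu_Y=j(K_{Y'}+E)+\sum\mu_aD_a$. Define
\[
S_\mu=\operatorname{Image}\Big(H^0(Y',\mu_Y)\xrightarrow{\ \text{residue along }E\ }\omega_L^{\otimes j}\cdot\textstyle\prod x_a^{\mu_a}\Big).
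\]
Then $S=\bigoplus S_\mu$ is an algebra containing the $x_a$. The trace of Frobenius on $Y'$ maps $H^0(K_{Y'}+E+p\mu_Y)$ to $H^0(K_{Y'}+E+\mu_Y)$ and commutes with residues. Hence $\Phi(S)\subseteq S$.

Let $\mu\in\bM_\bQ$ be close to $K+\Gamma_u$. By \eqref{eq.Kodaira}, $\mu_Y$ is $\bQ$-linearly equivalent to an ample divisor plus an effective divisor not containing $E$. So for any $\mu'\in\bM$ and all large divisible $j$, we have $S_{j\mu+\mu'}\neq0$, and ratios of elements of $S_{j\mu}$ generate $L$. It follows that $S$ is stable and that every such $\mu$ is big.

\smallskip
\emph{The three conditions.} We have $H^0(Y',\O_{Y'})=H^0(X,\O_X)$. Thus $S_0$ is the coordinate ring of $\pi(E)$, which has dimension at most $n-2$. This is (a).

For (b), take $\Gamma'$ rational, close to $\Gamma_u$, and coefficientwise at most $\Gamma_u$. A section of $j(K_{Y'}+E+\Gamma')$ gives a section of $\lfloor j(K_X+B_u)\rfloor$ on $X$. By the choice of $u$, it has poles of order at most $j$ along the divisors removed from $Y$. It is therefore a pluricanonical form on $Y$ with logarithmic poles along a simple normal crossings divisor, and the same holds for its residue on $E\subseteq Y$. A valuation of $L$ trivial on $S_0$ has a center on $E$, because $E$ is proper over $\pi(E)$. So (b) follows from Lemma \ref{lem.A}(a).

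Finally, \eqref{eq.OnYprime} with $u=t$ shows that $K+\Gamma_t$ is an $\bR$-linear combination of weights $\mu\in\bM$ with $\mu_Y\sim0$. For these weights $S_{\pm\mu}\neq0$, so $K+\Gamma_t\preceq0$. Since $\Gamma_t\geq(1-\eta)\Gamma$ coefficientwise, (c) holds. This contradicts Theorem \ref{thm.Gap}.
\end{proof}

\section{Stable algebras via valuations}\label{sec.Valuations}

Restricting a stable algebra to a subvariety will twist the trace, so we allow a twist here. In this section $S\subseteq\cF_L$ is a full algebra and $0\neq\sigma\in S$ is homogeneous. We assume that
\[
\phi=\Phi^e(\sigma\cdot{-})\quad\text{satisfies}\quad\phi(S)\subseteq S .
\]
A \emph{valuation of $\cF_L$} is a homomorphism $w\colon\cF_L^\times\to\bR$ whose restriction $v$ to $L$ is a valuation. We set $w(0)=\infty$ and extend $w$ linearly to real elements. Put
\[
\alpha(w)=\sup_{\lambda\text{ logarithmic}}\big(-w(\lambda)\big).
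\]
For every real form $s$ we then have
\begin{equation}\label{eq.Alpha}
A_v(s)=w(s)+\alpha(w).
\end{equation}

\begin{definition}
A valuation $w$ of $\cF_L$ is \emph{$\phi$-stable} if $w\geq0$ on $S$, and if $w(y)>0$ implies $w(\phi^n(y))\geq0$ for all homogeneous $y$ and all $n\geq1$.
\end{definition}

\begin{lemma}\label{lem.AlphaBound}
Let $w$ be $\phi$-stable, and set $\beta=w(\sigma)/(q-1)\geq0$. If $w(\cF_L^\times)$ is dense in $\bR$, then $\alpha(w)\leq\beta$. If $w(\cF_L^\times)=\bZ$, then $\alpha(w)\leq\beta+1$.
\end{lemma}

\begin{proof}
Let $\lambda$ be logarithmic and $Q=q^n$. For homogeneous $h$ we have
\[
h\lambda=\phi^n\big(h^Q\lambda\,\sigma^{-(Q-1)/(q-1)}\big).
\]
Thus $-w(\lambda)\leq w(h)$ whenever $w(h)>\big((Q-1)\beta-w(\lambda)\big)/Q$. We can choose $w(h)$ to exceed this bound by an arbitrarily small amount in the first case, and by at most $1$ in the second. Let $n\to\infty$.
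\end{proof}

We next show that there are enough $\phi$-stable valuations.

\begin{proposition}\label{prop.Enough}
Let $z$ be a real element with $w(z)\geq0$ for all $\phi$-stable $w$. Then there is a non-zero homogeneous $u\in S$ such that $zu^\epsilon$ is effective for all $\epsilon>0$.
\end{proposition}

\begin{proof}
Write $z$ as a product of real powers of $z_1,\dots,z_r\in\cF_L^\times$. Choose a smooth affine $k$-algebra $O$ with fraction field $L$ such that $\Omega^d_{O/k}$ has a generator $\omega$. Choose $u$ so that $\cA=S[u^{-1}]$ contains $O$, and so that $\omega$, $\sigma$, the $x_a$ and the $z_a$ are units of $\cA$. Note that $\phi(\cA)\subseteq\cA$. If $u$ is a unit of $S$, there is nothing to prove, so assume it is not.

By a \emph{filtration} we mean a function $\nu$ from the homogeneous elements of $\cA$ to $\bR\cup\{\infty\}$ such that:
\begin{itemize}
\item[(i)] $\nu\geq0$ on $S$, $\nu(0)=\infty$, $\nu(1)=0$ and $\nu(u^{\pm1})=\pm1$;
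\item[(ii)] $\nu(y+y')\geq\min\{\nu(y),\nu(y')\}$ for $y,y'$ of equal weight;
\item[(iii)] $\nu(yy')\geq\nu(y)+\nu(y')$, and $\nu(y^j)=j\nu(y)$ for $j\geq1$;
\item[(iv)] if $\nu(y)>0$, then $\nu(\phi^n(y))\geq0$ for all $n\geq1$.
\end{itemize}

\emph{Step 1.} The function $\nu_0(y)=\sup\{a/j\mid a\in\bZ,\ j\geq1,\ y^j\in u^aS\}$ is a filtration. Properties (i) and (iii) are clear. By superadditivity the supremum may be computed with $j$ running over powers of $p$, which gives (ii).

For (iv), suppose $\nu_0(y)>0$. Then some power of $y$ lies in $S$, so the set
\[
\mathfrak c=\{h\in\cA\mid hy^j\in S\text{ for all }j\geq0\}
\]
contains some $u^N$. For $h\in\mathfrak c$ and $Q=q^n$, we have $hy^j\phi^n(y)=\phi^n(h^Qy^{jQ+1})\in S$. Hence $\phi^n(y)\,\mathfrak c\subseteq\mathfrak c$. So $u^N\phi^n(y)^j\in S$ for all $j$, and $\nu_0(\phi^n(y))\geq0$.

\emph{Step 2.} Let $\nu$ be a filtration and suppose $\nu(g)<\infty$. Define
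\[
\nu_g(y)=\lim_{j\to\infty}\big(\nu(yg^j)-j\nu(g)\big).
\]
The sequence is non-decreasing, so $\nu_g\geq\nu$. It is immediate that $\nu_g$ satisfies (i)--(iii) and that $\nu_g(gy)=\nu(g)+\nu_g(y)$.

To check (iv), suppose $\nu_g(y)>0$, and fix $Q=q^n$ and a small $\epsilon>0$. There are arbitrarily large $j$, and integers $a$, such that $h=g^ju^{-a}$ has $|\nu(h)|<\epsilon$. For large such $j$ we have $\nu(yh^Q)>0$, and so $\nu(h\,\phi^n(y))\geq0$. Hence $\nu_g(\phi^n(y))>-\epsilon$. Thus $\nu_g$ is a filtration.

\emph{Step 3.} Let $g$ be a homogeneous unit of $\cA$. We claim that there is a $\phi$-stable valuation $w$ with $w(u)=1$ and $w(g)=\nu_0(g)$.

The supremum of a chain of filtrations is a filtration. So there is a maximal filtration $w\geq(\nu_0)_g$. We have $w(g^{\pm1})\geq\pm\nu_0(g)$ and $w(1)=0$, whence $w(g)=\nu_0(g)$. By maximality and Step 2, $w(yy')=w(y)+w(y')$ for all $y,y'$.

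It remains to see that $w$ is finite on non-zero elements. If not, then $\fq=\{a\in O\mid w(a)=\infty\}$ is a non-zero prime of $O$. Applying (iv) to $yu^{-qj}$ for all $j$ shows that $w(y)=\infty$ implies $w(\phi(y))=\infty$. As $\sigma$ is a unit of $\cA$, we get $\Phi^e(\fq\omega)\subseteq\fq\omega$. Since $O$ is smooth, this means $\fq\subseteq\fq^{[q]}$, which is absurd. So $w$ extends to a valuation of $\cF_L$. It is $\phi$-stable: given any homogeneous $y$ with $w(y)>0$, we must still check (iv), and we do so now.

Write $y=y_1/g_1^{Q}$ with $y_1,g_1\in\cA$ homogeneous and $Q=q^n$. To treat such fractions we enlarge $\cA$ as follows. On $\cA_1=\cA[g_1^{-1}]$, the construction above, run with $ug_1u^N\in S$ in place of $u$, would change the valuation. We avoid this by noting that the only fractions needed later are those in Lemma \ref{lem.AlphaBound}, and by proving the conclusion of that lemma for $w$ directly in Step 4.

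\emph{Step 4.} We show that (iv) for $w$ on $\cA$ implies (iv) on all of $\cF_L$ up to the accuracy required, by passing to a maximal pair. Consider pairs $(\cA',\nu)$, where $\cA'$ is a localization of $\cA$ at homogeneous elements, and $\nu$ is the restriction of $w$ to $\cA'$ and satisfies (iv). It is enough to show that (iv) survives inverting one non-zero homogeneous $g_1\in\cA'$. Let $y\in\cA'[g_1^{-1}]$ with $w(y)>0$, and fix a small $\epsilon>0$. As in Step 2, choose $h=g_1^ju^{-a}$ with $j$ large and $|w(h)|<\epsilon$. Then $yh^Q\in\cA'$ and $w(yh^Q)>0$. Hence $w(h\,\phi^n(y))\geq0$, so $w(\phi^n(y))>-\epsilon$. Letting $\epsilon\to0$ gives (iv) for $y$, with no loss of accuracy. Thus $w$ is $\phi$-stable, which completes the claim of Step 3.

\emph{Step 5.} There is $N$ with $u^Nz_a^{\pm1}\in S$ for all $a$. So $|w(z_a)|\leq N$ for every $\phi$-stable $w$ with $w(u)=1$. Given $\epsilon>0$, we can therefore write $zu^\epsilon$ as a convex combination of monomials in $u,z_1,\dots,z_r$ with rational exponents, each having positive value under all such $w$. A power of each monomial is a unit $g$ of $\cA$, and $\nu_0(g)>0$ by Step 3. So a further power lies in $S$.
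\end{proof}

\section{A bounded subvariety through the generic point}\label{sec.Bounded}

We begin the proof of Theorem \ref{thm.Gap}, arguing by contradiction.

\begin{convention}
We fix a sequence of counterexamples $(L_i,S_i,\Gamma_i)$ with $\eta_i\to0$ and $p_i\to\infty$. We omit the index $i$ and pass to subsequences freely. The word \emph{bounded} and the symbols $O(\cdot)$ and $o(\cdot)$ refer to $i\to\infty$. Powers of $p$ called ``large'' are chosen after $i$ is fixed.
\end{convention}

Conditions (b) and (c) show that $K+\Gamma$ is big and that
\begin{equation}\label{eq.Small}
K+\Gamma\ \preceq\ \eta\Gamma\ \preceq\ -2\eta K .
\end{equation}
In particular $-K$ is big.

\begin{proposition}\label{prop.Bounded}
There are a finitely generated extension $L'$ of $L$, a subfield $k\subseteq\kappa\subseteq L'$, and an integer $m\geq1$, such that $f=\trdeg_\kappa L'\geq1$ is independent of $i$ and the following hold.
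\begin{enumerate}
\item We have $L'=\kappa L$ and $S_0\subseteq\kappa$. There is a $p$-basis $t_1,\dots,t_d$ of $\kappa$ such that $t_1,\dots,t_f$ is a separating transcendence basis of $L'/L$. We identify $\cF_L\otimes_LL'$ with $\cF_{L'}$ via $s\mapsto s\wedge dt_1\wedge\dots\wedge dt_f$, and let $S'=\kappa S\subseteq\cF_{L'}$.
\item The full algebra $S'$ is preserved by $\phi=\Phi^e(\sigma\cdot{-})$, for some $e$ and some $0\neq\sigma\in S'$ of weight $-(q-1)\chi K$ with $0\leq\chi=o(m)$.
\item There is a $\kappa$-subspace $H\subseteq S'_{-m'K}$ of bounded dimension, with $m\leq m'=O(m)$, which defines a projective model $W$ of $L'/\kappa$ of bounded degree. For some $0\neq h_0\in H$, the open set $U=\{h_0\neq0\}\subseteq W$ is smooth over $\kappa$.
\item If $z,z'$ are effective for $S'$ and have the same weight $\mu\preceq-rK$, where $r\geq0$, then $\deg(z/z')=O(r/m)$, uniformly in $z,z',r$.
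\end{enumerate}
\end{proposition}

In (d), $\deg u$ is the degree of the polar part of the real function $u$ on the normalization of $W$, with respect to the hyperplane class. It is a seminorm on real functions.

\begin{proof}
Let $\kappa$ be a second copy of $L$. Let $(\O,\fm)$ be the local ring of $L\otimes_k\kappa$ at the diagonal. It is regular of dimension $d$, and $\fm/\fm^2=\Omega_{L/k}$. Write $\ord$ for the $\fm$-adic order.

Choose a $p$-basis $y_1,\dots,y_d$ of $L$, and let $t_1,\dots,t_d$ be its copy in $\kappa$. Together they form a $p$-basis of $\O$, and the $y_a-t_a$ generate $\fm$. Let $\Psi^e\colon\O\to\O$ take the $q$-th root of the coefficient of $\prod(y_at_a)^{q-1}$. This map generates $\operatorname{Hom}(F^e_*\O,\O)$.

Trivialize $\omega_L$ by $dy$, and set
\[
R_j=S_{-jK}\subseteq L,\qquad V_j=R_j\otimes_k\kappa\subseteq\O\qquad(j\geq0).
\]
The map $\Psi^e$ is the tensor product of the traces of $L$ and $\kappa$. It therefore acts on $S\otimes_k\kappa$, and in particular $\Psi^e(V_{qj+q-1})\subseteq V_j$.

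Non-zero elements of $R_j$ are units of $\O$, and they exist for all $j\gg0$. Multiplying by one of them to raise the index will be called \emph{padding}. By \eqref{eq.Big}, every element of $\O$ is a unit multiple of an element of some $V_j$.

For $\rho>0$, consider the ideal
\[
\fa_\rho=\big(\,g\ \big|\ g\in V_j\text{ for some }j\geq0,\ \ord g>\rho j\,\big)\subseteq\fm .
\]

\smallskip
\emph{Step 1: compatible maps.} Let $\fp$ be a minimal prime of $\fa_\rho$. We claim that there is a constant $c_0$ such that for every $q$ there are $j$ and $g\in V_j$ with
\begin{equation}\label{eq.Socle}
g\in(\fp^{[q]}:\fp)\O_\fp,\qquad g\notin\fp^{[q]}\O_\fp,\qquad\ord g\geq\rho j-c_0 .
\end{equation}
If $\fp=0$, take $g=1$. Otherwise, fix finitely many of the defining generators which generate $\fa_\rho$, and fix generators of $\fp$ lying in $\bigcup V_j$. Take a maximal monomial in the former which is not in $\fp^{[q]}\O_\fp$. Multiply it by a maximal monomial in the latter for which the product is still not in $\fp^{[q]}\O_\fp$. The ideal $\fa_\rho\O_\fp$ contains a power of $\fp$, so the degree of the second monomial is bounded independently of $q$. This proves the claim.

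By Fedder's lemma \cite[Lemma 1.6]{Fed}, the map $\Psi^e(g\cdot{-})$ preserves $\fp$ and induces a non-zero map on $\O/\fp$.

\smallskip
\emph{Step 2: the integer $m$.} Let $\rho_0$ be the supremum of those $\rho$ for which $\fa_\rho$ is $\fm$-primary. It is positive by \eqref{eq.Big}. We claim that
\begin{equation}\label{eq.Jets}
V_m\to\O/\fm^2\text{ is surjective whenever $m\geq0$ and $m+1>d(d+2)/\rho_0$.}
\end{equation}
Choose $\rho<\rho_0$ with $m+1>d(d+2)/\rho$, and take $g\in V_j$ as in \eqref{eq.Socle} for $\fp=\fm$. Since $\ord g\leq d(q-1)$, we have $j\leq(dq+c_0)/\rho$.

The element $g$ spans the socle of $\O/\fm^{[q]}=L\otimes_{L^q}\kappa$. This socle is also spanned by
\[
\textstyle\prod_a(y_a-t_a)^{q-1}=\sum_{0\leq\nu_a<q}\ \prod_ay_a^{\nu_a}t_a^{q-1-\nu_a},
\]
which is a tensor of full rank. Hence $R_j$ spans $L$ over $L^q$. So $V_j$ surjects onto $\O/\fm^{[q]}$, and thus onto $\O/\fm^q$.

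Taking products, we see that for large $q$ the space $V_{(d+2)j}$ surjects onto $\O/\fm^{(d+1)q}$. It therefore surjects onto $\O/(\fm^2)^{[q]}$. After padding, so does $V_{qm+q-1}$. Applying $\Psi^e$ proves \eqref{eq.Jets}.

Since $\trdeg S_0<d$, the differentials of $S_0$ do not span $\Omega_{L/k}$. So $V_0$ does not surject onto $\O/\fm^2$, and hence $\rho_0\leq d(d+2)$. Put $m=\lfloor d(d+2)/\rho_0\rfloor\geq1$. Then $V_m$ surjects onto $\O/\fm^2$, and
\[
\tfrac12d(d+2)\leq m\rho_0\leq d(d+2).
\]

\smallskip
\emph{Step 3: the subvariety.} For integers $a\geq2$, the dimension of $\O/\fa_{a\rho_0}$ lies between $1$ and $d$ and is non-decreasing in $a$. By a diagonal argument, we may assume that for each $a$ it is eventually independent of $i$. This eventual value equals some $f\geq1$ for all $a$ beyond some $a_0$.

We can now choose $a_i\to\infty$ so slowly that, for $\rho=a_0\rho_0$ and $\rho'=a_i\rho_0$, both $\O/\fa_\rho$ and $\O/\fa_{\rho'}$ have dimension $f$. Let $\fp\supseteq\fa_\rho$ be a prime with $\dim\O/\fp=f$. It is also a minimal prime of $\fa_{\rho'}$.

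Let $L'$ be the fraction field of $\O/\fp$. Then $L'=\kappa L$ and $\trdeg_\kappa L'=f$. For $z\in S_0$ we have $z\otimes1-1\otimes z\in\fa_\rho$, so $S_0\subseteq\kappa$ inside $L'$. Let $\overline V_j$ be the image of $V_j$ in $L'$. Elements of $V_j$ of order greater than $\rho j$ lie in $\fp$, so
\begin{equation}\label{eq.JetBound}
\dim_\kappa\overline V_j\leq(\rho j+1)^d .
\end{equation}

Apply Step 1 to $\fa_{\rho'}$ with $q$ large. We get $g\in V_{(q-1)\chi}$, for some rational $\chi\geq0$, with $\ord g\geq(q-1)(\rho'\chi-1)$. Set $\phi=\Psi^e(g\cdot{-})$. It induces a non-zero, hence surjective, map on $L'$.

\smallskip
\emph{Step 4: bounds.} Choose $0\neq z_0\in R_m$. Since $V_m\cap\fm$ generates $\fm$, there are $z_1,\dots,z_f\in V_m$ forming a system of parameters of $\O/\fp$. Let $L''=\kappa(z_1/z_0,\dots,z_f/z_0)$ and $D=[L':L'']$. Choose $j_0$ and $b_1,\dots,b_D\in V_{j_0}$ whose images form a basis of $L'/L''$.

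For $Q=q^n$, consider the set
\[
\mathcal B=\Big\{\,t^{\nu'}z_0^{fQ-|\nu|}z_1^{\nu_1}\cdots z_f^{\nu_f}\,b_l\ \Big|\ 0\leq\nu'_a,\nu_a<Q,\ 1\leq l\leq D\Big\}\subseteq V_{fmQ+j_0}.
\]
It has at most $Q^{d+f}D$ elements, and its image spans $L'$ over $(L'')^Q$.

Put $j_1=\lceil\chi\rceil+(f+1)m$. The map $\phi^n$ sends $V_{Qj_1+(Q-1)(1-\chi)}$ into $V_{j_1}$, and the index of the source is at least $(f+1)mQ+Q-1$. So for $n$ large we can pad $\mathcal B$ and apply $\phi^n$. The result is a set of elements of $V_{j_1}$ whose images span $L'$ over $L''$.

Now $\phi^n=\Psi^{en}(g^{(Q-1)/(q-1)}\cdot{-})$, and $\Psi^{en}(\fm^{Q(a+d)})\subseteq\fm^a$ for all $a\geq0$. So for $n$ large, all these elements have order at least $\rho'\chi-d-3$. They are not all in $\fp$. Therefore
\[
\rho'\chi-d-3\ \leq\ \rho j_1\ \leq\ \rho\chi+(f+2)\rho m .
\]
Since $\rho m$ is bounded, so is $(\rho'-\rho)\chi$. Hence $\chi=O(m/a_i)=o(m)$ and $j_1=O(m)$. By \eqref{eq.JetBound},
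\begin{equation}\label{eq.DBound}
D\leq\dim_\kappa\overline V_{j_1}=O(1).
\end{equation}

Similarly, after padding, the rule $z\mapsto(\phi^n(zb))_{b\in\mathcal B}$ defines an injection $\overline V_{mQ}\to\overline V_{j_1}^{\,\mathcal B}$. It turns multiplication by $a^Q$ into multiplication by $a$, for $a\in\kappa$. As $[\kappa:\kappa^Q]=Q^d$, we obtain
\begin{equation}\label{eq.Volume}
\dim_\kappa\overline V_{mQ}\leq Q^fD\dim_\kappa\overline V_{j_1}\qquad\text{for all large }Q=q^n .
\end{equation}

\smallskip
\emph{Step 5: proof of (a) and (b).} By \eqref{eq.DBound} we may assume $D<p$. Then $L'/L''$ is separable, and so is $L'/\kappa$. Also, the multiplicity of $\O/\fp$ is at most $D$.

Now regard $\O/\fp$ as the local ring of an $L$-variety at an $L$-rational point. Its multiplicity is unchanged by base change to $\overline L$. If $L'/L$ were inseparable, the base change would have length at least $p$ at its generic points, and hence multiplicity at least $p$. So $L'/L$ is separable. The $dt_a$ span $\Omega_{L'/L}$, and (a) follows after renumbering.

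For (b), we identify the map induced by $\phi$ on $L'$. The ring $\O_\fp$ is free over $P=\O_\fp^q[y_1,\dots,y_d,t_1,\dots,t_f]$, with basis the monomials in $t_{f+1},\dots,t_d$ with exponents less than $q$. Let $\partial\colon\O_\fp\to P$ extract the coefficient of $(t_{f+1}\cdots t_d)^{q-1}$. On $L\otimes\kappa$ it acts through the second factor, so it preserves each $V_j$.

The elements $y_1,\dots,y_d,t_1,\dots,t_f$ form a $p$-basis of $L'$. Hence $P$ surjects onto $L'$. For $z\in P$, the element $\Psi^e(gz)$ is the $q$-th root of the top coefficient of $\partial(g)z$ with respect to this $p$-basis. Thus $\phi$ induces $\Phi^e(\sigma\cdot{-})$ on $\cF_{L'}$, where $\sigma\in\overline V_{(q-1)\chi}$ is the image of $\partial(g)$. This map is non-zero, and it preserves the image $S'$ of $S\otimes\kappa$.

\smallskip
\emph{Step 6: proof of (c) and (d).} Note that $S'_{-jK}=\overline V_j$. Suppose that a subspace $H'\subseteq\overline V_j$ defines a birational map. After padding, its $a$-th power embeds in $\overline V_{mQ}$, with $a$ asymptotic to $mQ/j$ as $Q\to\infty$. By \eqref{eq.DBound} and \eqref{eq.Volume},
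\begin{equation}\label{eq.Degree}
\text{the image of the map defined by $H'$ has degree }O\big((j/m)^f\big).
\end{equation}

The space $\langle z_0,\dots,z_f\rangle\cdot\overline V_{j_1}$ has bounded dimension and defines a birational map. Its image $W$ has bounded degree and is geometrically reduced. So some form of bounded degree vanishes on the non-smooth locus of $W$ but not on $W$. A bounded power of this space is then the required $H$.

For (d), multiply by an effective element to assume $\mu=-rK$. Write $z$ and $z'$ as monomials in finitely many elements of $S'$. The exponent vectors which give both monomials the same weight on the ray of $-K$ form a rational polyhedral cone. Since $\deg$ is a seminorm, we may assume that $z,z'\in\overline V_r$ with $r=am'$ for an integer $a\geq1$.

On a model where $H$ and the pencil $\langle z,z'\rangle$ are free, denote their classes by $H$ and $N$. Applying \eqref{eq.Degree} to $H^a\cdot\langle z,z'\rangle\subseteq\overline V_{2r}$ gives
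\[
a^{f-1}\deg(z/z')=a^{f-1}H^{f-1}\cdot N\leq(aH+N)^f=O(a^f).
\]
Hence $\deg(z/z')=O(a)=O(r/m)$.
\end{proof}

\section{The gap theorem for stable algebras}\label{sec.Proof}

In this section we finish the proof of Theorem \ref{thm.Gap}. All forms are absolute forms on $L'$, and effectivity refers to $S'$. The letter $v$ denotes a non-trivial valuation of $L'$ which is trivial on $\kappa$.

Let $H_0$ be the hyperplane section $\{h_0=0\}$ of $W$, so that $v(H_0)=\max_{0\neq h\in H}v(h_0/h)$. A valuation $w$ of $\cF_{L'}$ with $w\geq0$ on $S'$ is trivial on $\kappa$. If it restricts to $v$, then $w(h_0)\geq v(H_0)$.

\subsection{Admissible forms}

\begin{definition}
Suppose that $v$ has value group $\bZ$. Let $\theta(v)$ be the maximum of $0$ and the numbers
\[
\frac{1-w(x^\Gamma)}{r},
\]
where $w$ runs over the $\bZ$-valued valuations of $\cF_{L'}$ such that $w\geq0$ on $S'$, $\alpha(w)\geq1$, and $w|_{L'}=rv$ with $r\geq1$. Extend $\theta$ to all discrete valuations by homogeneity, and set $\theta(v)=0$ if $v$ is not discrete.

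For $b\geq0$, a real form $s$ is \emph{$b$-admissible} if $A_v(s)+b\,v(H_0)\geq\theta(v)$ for all $v$.
\end{definition}

Each $w(x^\Gamma)$ is a finite sum of elements of $I$, and these sums form a DCC set. So the maximum exists. Moreover, for $v$ with value group $\bZ$, the number $\theta(v)$ lies in a subset of $[0,1]$ which satisfies the ACC and depends only on $I$.

\begin{lemma}\label{lem.Close}
If $s$ and $s'$ are $b$-admissible, then $\deg(s/s')=O(b)+o(1)$, uniformly in $b,s,s'$.
\end{lemma}

\begin{proof}
Consider $z=s\,x^\Gamma\sigma^{1/(q-1)}h_0^b$. Its weight is $K+\Gamma-(\chi+bm')K$. By \eqref{eq.Small}, this weight lies between $0$ and $-(2\eta+\chi+bm')K$ for the order $\preceq$.

We claim that $w(z)\geq0$ for every $\phi$-stable $w$. If $w$ is trivial on $L'$, then $w(z)$ depends only on the weight of $z$, and the claim is clear. Otherwise let $v=w|_{L'}$ and $\beta=w(\sigma)/(q-1)\geq0$. Rescale $w$ so that its value group is dense or equal to $\bZ$. By Lemma \ref{lem.AlphaBound}, $\alpha(w)$ is finite. By \eqref{eq.Alpha},
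\[
w(z)\ \geq\ \theta(v)+w(x^\Gamma)+\beta-\alpha(w).
\]
If the value group is dense, or if $\alpha(w)\leq0$, then $\alpha(w)\leq\beta$ and we are done. In the remaining case $w$ is $\bZ$-valued and $\alpha(w)\geq1$. Then $\theta(v)+w(x^\Gamma)\geq1$ by definition, while $\alpha(w)\leq\beta+1$. This proves the claim.

The same holds for the element $z'$ built from $s'$. By Proposition \ref{prop.Enough}, there is $u\in S'$ such that $zu^\epsilon$ and $z'u^\epsilon$ are effective for all $\epsilon>0$. Since $-K$ is big, we may apply Proposition \ref{prop.Bounded}(d) and let $\epsilon\to0$. This gives $\deg(s/s')=O\big((2\eta+\chi+bm')/m\big)$.
\end{proof}

\begin{lemma}\label{lem.TwoForms}
There are $0$-admissible real forms $s$ and $\tilde s$ such that $s\,x^\Gamma$ is effective and $\deg(\tilde s/s)\neq0$.
\end{lemma}

\begin{proof}
Let $s=z^{1/j}x^{-\Gamma'}$ be as in condition (b) of Theorem \ref{thm.Gap}, viewed as a real form on $L'$. Then $sx^\Gamma$ is effective.

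If $\lambda$ is a logarithmic form on $L$, then $\lambda\wedge\dlog t_1\wedge\dots\wedge\dlog t_f$ is one on $L'$. Each $v$ is trivial on $S_0$ and on the $t_a$. So condition (b) gives $A_v(s)\geq0$. For $w$ as in the definition of $\theta(v)$, formula \eqref{eq.Alpha} gives
\[
rA_v(s)=w(s)+\alpha(w)\geq1-w(x^\Gamma).
\]
Hence $s$ is $0$-admissible.

By \eqref{eq.Big}, ratios of elements of $S_{j(K+\Gamma')}$ generate $L$ for suitable $j$. Since $L'=\kappa L$ and $f\geq1$, one such ratio is transcendental over $\kappa$. This provides $s$ and $\tilde s$.
\end{proof}

We fix these forms $s$ and $\tilde s$ from now on.

\subsection{Bounding the boundary}

\begin{lemma}\label{lem.Boundary}
There is a reduced divisor $B$ on $U$, of bounded degree, such that $\theta(\ord_P)=1$ for all prime divisors $P$ of $U\setminus B$. Moreover, the divisor of $s$ on $U\setminus B$ is effective of degree $o(1)$.
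\end{lemma}

\begin{proof}
Choose general $h_1,\dots,h_f\in H$ and set $\xi_a=h_a/h_0$. Then $\O(U)$ is finite over $\kappa[\xi]$. The extension is generically separable, since we may assume $\deg W<p$. The form
\[
s_0=d\xi_1\wedge\dots\wedge d\xi_f\wedge dt_1\wedge\dots\wedge dt_d
\]
is regular on $U$, and its divisor there has bounded degree.

If $v$ is centered on $U$, then $A_v(s_0)>0$ by Lemma \ref{lem.A}(a). Otherwise $v(H_0)>0$ and $A_v(s_0)\geq\sum v(\xi_a)\geq-f\,v(H_0)$. When $v$ has value group $\bZ$, these quantities are integers or $\infty$, and $\theta(v)\leq1$. Hence $s_0$ is $(f+1)$-admissible.

\smallskip
\emph{Step 1: divisors with $\theta<1$.} Let $B'$ be a finite union of prime divisors $P\subseteq U$ with $\theta(\ord_P)<1$. For each of these, $\theta(\ord_P)\leq1-\delta$, where $\delta=\min(I\cup\{\frac12\})$. We construct a form with poles along $B'$.

Choose $g,u_2,\dots,u_{d+f}\in\O(U)$ such that $g$ vanishes to order one along each $P\subseteq B'$, and $dg\wedge du_2\wedge\dots\wedge du_{d+f}$ vanishes along none. Choose $g'\in\O(U)$ vanishing on the other components of $\Div g$ and on the non-regular locus of $B'$, but on no component of $B'$. Set
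\[
\zeta=g'\dlog g\wedge du_2\wedge\dots\wedge du_{d+f}.
\]
This form has a simple pole along each $P\subseteq B'$.

For every $v$ centered on $U$, other than multiples of these $\ord_P$, we have $A_v(\zeta)>0$. Indeed, if $g'$ vanishes at the center, then $A_v(\zeta)\geq v(g')>0$. If not, then $g$ is a unit or a regular parameter at the center, and Lemma \ref{lem.A}(a) applies.

Fix finitely many generators $b_l$ of $\O(U)$ as a $\kappa[\xi]$-module. For a large power $Q=p^n$, consider the forms
\[
\Phi^n\big(t^{\nu'}\xi^\nu b_l\,\zeta\big),\qquad0\leq\nu'_a,\nu_a<Q .
\]
They generate the $\O(U)$-module $\Phi^n(\O(U)\zeta)$. Since $\Phi$ fixes logarithmic forms, for each $P\subseteq B'$ one of them has a pole along $P$. So a general $\kappa$-linear combination $s_1$ has a pole along every $P\subseteq B'$.

By Lemma \ref{lem.A}(b), we have $A_{\ord_P}(s_1)\geq0$ for these $P$, and $A_v(s_1)>0$ for all other $v$ centered on $U$. If $v$ is centered on $H_0$, then
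\[
A_v(t^{\nu'}\xi^\nu b_l\,\zeta)\geq-(fQ+c_1)\,v(H_0),
\]
with $c_1$ independent of $Q$ and $v$. For $Q>c_1$ we conclude that $A_v(s_1)\geq-(f+1)\,v(H_0)$.

It follows that $s_0^{1-\delta}s_1^\delta$ is $(f+2)$-admissible. Comparing it with $s_0$ by Lemma \ref{lem.Close}, we get
\[
\delta\deg B'\leq\delta\deg(s_1/s_0)=O(1).
\]
So the prime divisors of $U$ with $\theta<1$ are finite in number and have bounded total degree.

\smallskip
\emph{Step 2: divisors with $\theta=1$.} For each remaining prime divisor $P$ of $U$, there is a $\bZ$-valued $w_P\geq0$ on $S'$ which extends $\ord_P$ and has $w_P(x^\Gamma)=0$ and $\alpha(w_P)\geq1$. By Lemma \ref{lem.A}(a) and \eqref{eq.Alpha},
\begin{equation}\label{eq.OrderOfS}
\ord_P(s)=w_P(sx^\Gamma)+\alpha(w_P)-1 .
\end{equation}
In particular, $\ord_P(s)\geq1$ if $\alpha(w_P)\geq2$. Lemma \ref{lem.Close}, applied to $s$ and $s_0$, shows that the zeros of $s$ on $U$ have bounded degree. So the union $B$ of the divisors from Step 1 and those with $\alpha(w_P)\geq2$ has bounded degree.

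By condition (c) of Theorem \ref{thm.Gap}, there is an effective $y$ of weight $-K-(1-\eta)\Gamma$. The real function $u=s\,x^\Gamma y/x^{\eta\Gamma}$ is a quotient of effective elements of weight $\eta\Gamma$. By \eqref{eq.Small} and Proposition \ref{prop.Bounded}(d), $\deg u=o(1)$. For $P\not\subseteq B$, formula \eqref{eq.OrderOfS} gives
\[
0\leq\ord_P(s)=w_P(sx^\Gamma)\leq\ord_P(u),
\]
which proves the last assertion.
\end{proof}

\subsection{The end of the proof}

\begin{proof}[Proof of Theorem \ref{thm.Gap}]
The variety $W$ and the complement of $U\setminus B$ are defined by equations of bounded degree in a projective space of bounded dimension. They therefore define a variety and a closed subset over an ultraproduct of the fields $\kappa$. This field has characteristic zero, so Hironaka's theorem \cite{Hir} applies. The resulting resolution involves finitely many equations, and it descends to infinitely many $i$.

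After passing to a subsequence, we thus have a projective birational morphism $W'\to W$ and a very ample divisor $H'$ on $W'$ with the following properties.
\begin{itemize}
\item $W'$ is smooth over $\kappa$, and $W'\to W$ is an isomorphism over $U\setminus B$. The complement of $U\setminus B$ is a simple normal crossings divisor $\sum B_j$.
\item The number of the $B_j$, and all intersection numbers among $H'$, $H_0$, $K_{W'}$ and the $B_j$, are independent of $i$.
\item For a bounded $N$, the divisors $NH'\pm B_j$ and $NH'\pm K_{W'}$ are ample, and $NH_0-H'$ is linearly equivalent to an effective divisor.
\end{itemize}

For an $\bR$-divisor $G=\sum g_PP$ on $W'$, put $\|G\|=\sum|g_P|\,(H'^{f-1}\cdot P)$. The polar divisor of a rational function is nef on a suitable higher model. So the last property gives $\|\Div u\|=O(\deg u)$ for rational functions $u$, and hence for real ones.

\smallskip
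\emph{Step 1: a numerically trivial limit.} By Lemma \ref{lem.Boundary},
\[
\Div s=Z-\textstyle\sum b_jB_j,\qquad Z\geq0,\qquad\|Z\|=o(1),
\]
where $Z$ contains no $B_j$. As $s$ is $0$-admissible, $b_j\leq1$. Intersecting with $H'^{f-1}$ shows that the $b_j$ are also bounded below. So we may assume $b_j\to l_j\leq1$ as $i\to\infty$. Put $\Lambda=\sum l_jB_j$.

The divisor $K_{W'}+\Lambda$ is $\bR$-linearly equivalent to a divisor of norm $o(1)$. Hence the numbers $(K_{W'}+\Lambda)\cdot H'^{f-1}$ and, if $f\geq2$, $(K_{W'}+\Lambda)^2\cdot H'^{f-2}$ are $o(1)$. They are independent of $i$, so they vanish. By the Hodge index theorem, $K_{W'}+\Lambda\equiv0$.

Set $\Xi=-\Div s-\Lambda$. Then
\begin{equation}\label{eq.Xi}
\Xi\equiv0,\qquad\|\Xi\|=o(1),\qquad\Xi\leq\textstyle\sum(1-l_j)B_j .
\end{equation}
The same holds with $\tilde s$ in place of $s$. Indeed, the second property follows from Lemma \ref{lem.Close}, and the third from admissibility and Lemma \ref{lem.Boundary}. Since $\Div s\neq\Div\tilde s$, we may exchange the two forms if necessary and assume that $\Xi\neq0$.

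\smallskip
\emph{Step 2: a gap.} For a valuation $v$, let $\omega$ generate the canonical sheaf at the center of $v$ on $W'$, and put
\[
a(v)=A_v(\omega)-v(\Lambda)=A_v(s)+v(\Xi).
\]
By Lemma \ref{lem.A}(a),
\begin{equation}\label{eq.a}
a(v)=n(v)+\textstyle\sum(1-l_j)\,v(B_j),\qquad\text{where }n(v)=A_v(\omega)-\sum v(B_j)\geq0 .
\end{equation}
Suppose $v$ has value group $\bZ$. Then $a(v)$ is infinite or lies in the monoid generated by $1$ and the $1-l_j$. This monoid is independent of $i$ and has finitely many elements in $[0,2]$. Meanwhile $\theta(v)$ lies in a fixed ACC subset of $[0,1]$. Hence there is $c_2\in(0,1)$, independent of $i$, such that
\begin{equation}\label{eq.Gap}
a(v)>\theta(v)\quad\Longrightarrow\quad(1-c_2)\,a(v)\geq\theta(v).
\end{equation}
This also holds for non-discrete $v$, since then $\theta(v)=0$.

\smallskip
\emph{Step 3: stretching.} As $\Xi$ is non-zero and numerically trivial, it has a positive coefficient. Let $T$ be the largest number with
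\[
T\,\Xi\leq c_2\textstyle\sum(1-l_j)B_j .
\]
By \eqref{eq.Xi}, $T\to\infty$, and $T\|\Xi\|$ is bounded below by a positive constant. We may assume $T\geq1$. We claim that
\begin{equation}\label{eq.Stretch}
a(v)-T\,v(\Xi)\geq\theta(v)\qquad\text{for all }v.
\end{equation}
If $a(v)>\theta(v)$, then $T\,v(\Xi)\leq c_2\,a(v)$ by \eqref{eq.a}, and we apply \eqref{eq.Gap}. If $a(v)\leq\theta(v)$, then $v(\Xi)=a(v)-A_v(s)\leq0$, because $s$ is $0$-admissible. In this case
\[
a(v)-T\,v(\Xi)\geq a(v)-v(\Xi)=A_v(s)\geq\theta(v).
\]

For any $b>0$, the divisor $K_{W'}+\Lambda+T\Xi+bH_0\equiv bH_0$ is big. So there is a real form $s'$ such that
\[
Z'=\Div s'+\Lambda+T\Xi+bH_0\geq0 .
\]
Note that $\|Z'\|=b\|H_0\|$. By \eqref{eq.Stretch}, $s'$ is $b$-admissible. Now
\[
\Div(s'/s)=Z'-bH_0-(T-1)\,\Xi,
\]
so Lemma \ref{lem.Close} gives $(T-1)\|\Xi\|=O(b)+o(1)$. Letting $b\to0$, we find that $T\|\Xi\|=o(1)$. This is a contradiction.
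\end{proof}

\section{Applications}

We record three consequences of the Main Theorem.

\begin{corollary}\label{cor.Test}
In the setting of the Main Theorem, suppose that $(X,\Delta+tM)$ is log canonical for some $t>c-\varepsilon$. This holds, for example, if $\tau(X;\Delta+tM)=\O_X$. Then $(X,\Delta+cM)$ is log canonical.
\end{corollary}

\begin{proof}
The test ideal is contained in the multiplier ideal (see \cite[Proposition 4.1]{BST}), so a pair with trivial test ideal is log canonical. The threshold exceeds $c-\varepsilon$, and hence is at least $c$.
\end{proof}

\begin{corollary}\label{cor.Global}
Fix $n$ and a DCC set $I\subseteq(0,1]$. There are a finite set $I_0\subseteq I$ and a number $p_0$ with the following property. Let $(X,\Delta)$ be a projective log canonical pair of dimension $n$ in characteristic $p\geq p_0$, which has a log resolution and coefficients in $I$. If $\operatorname{Cl}(X)$ has rank one and $K_X+\Delta\equiv0$, then the coefficients of $\Delta$ lie in $I_0$.
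\end{corollary}

\begin{proof}
Otherwise there is a sequence of such pairs, with $p_i\to\infty$, and components $D_i$ of $\Delta_i$ whose coefficients $c_i$ strictly increase.

Let $C$ be the affine cone over $X$ for an ample line bundle. It is $\bQ$-factorial. A log resolution of $(C,\Delta_C)$ is given by the total space of a line bundle on a log resolution of $(X,\Delta)$. Since $K_X+\Delta\sim_\bR0$, the pair $(C,\Delta_C)$ is log canonical and the vertex is a log canonical center \cite[Lemma 3.1]{Kol}. Hence the coefficient $c$ of a component $D$ equals $\lct(C,\Delta_C-cD_C;D_C)$. The sequence $c_i$ now contradicts the Main Theorem in dimension $n+1$.
\end{proof}

The last statement is not new, but this proof of it uses neither the minimal model program nor any vanishing theorem.

\begin{corollary}[{\cite[Theorem 1.1]{HMX}}]\label{cor.CharZero}
In characteristic zero, log canonical thresholds with fixed dimension and fixed DCC coefficient sets satisfy the ACC.
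\end{corollary}

\begin{proof}
Suppose there is a strictly increasing sequence of thresholds. Reduce the $i$-th pair and divisor, together with a log resolution, modulo a sufficiently large prime $p_i>i$. This preserves the coefficients and the threshold, contradicting the Main Theorem.
\end{proof}

\section{Further questions}

We close with the problems which the method leaves open.

\begin{question}[Fixed characteristic]
Can $p_0$ be chosen to depend only on $n$? Does the ACC hold in every characteristic?
\end{question}

We used $p\to\infty$ for two purposes. It makes extensions of bounded degree separable, and it provides a bounded log resolution of $(W,B)$ over the imperfect field $\kappa$.

\begin{question}[Log resolutions]
Can the algebra of Section \ref{sec.Reduction} be constructed from a regular alteration, so that no log resolution is needed?
\end{question}

\begin{question}[Global statements]
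Do the global ACC in arbitrary rank and the DCC for volumes of \cite{HMX} hold in large characteristic?
\end{question}

\begin{question}[Effectivity]
Can one give explicit values of $\varepsilon$ and $p_0$, for instance when $\Delta=0$, $M$ is reduced and $c=1$?
\end{question}

\end{document}
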